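\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\curl}{\mathbf{curl}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Lower bounds on the number of electromagnetic resonances\\ of inhomogeneous dielectric media}
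\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A basic question in scattering theory is how many resonances a scatterer must possess. We study this question for Maxwell's equations in a medium whose permittivity $\epsilon$ is only assumed to be measurable, bounded, uniformly positive, and equal to one outside of a ball. We prove that the resonances $k_j$ control the regularity of the medium: for $0\le s\le 1/2$ the squared $\dot H^s$-norm of $\epsilon-1$ is at most a constant multiple of $\sum_j|k_j|^{2s-3}$. It follows, with no condition on the sign of the contrast, that the counting function of a medium with a jump is never $o(r^2)$, and that every medium with no positive Sobolev regularity attains the maximal order of growth three. We conclude by showing that infinitely many resonances also exist whenever the contrast is smooth or has one sign.
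\end{abstract}

\noindent\textbf{Key words.} scattering resonances, Maxwell's equations, inhomogeneous media, Fredholm determinants, trace inequalities

\smallskip
\noindent\textbf{AMS subject classifications.} 35B34, 35P25, 35Q61, 47B10

\section{Introduction}\label{sec_intro}

The resonances of a scatterer are the complex wave numbers at which it supports an outgoing field in the absence of an incident field (cf.\ \cite{dz}). They play the role of eigenvalues for an open system, and in optics the corresponding fields are known as quasinormal modes. Since the underlying problem is not self-adjoint, no general principle guarantees that resonances exist. Indeed, there are complex-valued potentials with none at all \cite{christiansen2006}. If $N(r)$ denotes the number of resonances of modulus at most $r$, then the upper bound $N(r)=O(r^3)$ is known for wide classes of problems in $\R^3$ \cite{sjostrand_zworski,zworski1989}, but lower bounds have proven much harder to obtain.

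Two classical methods apply to individual scatterers without symmetry or trapping. The first is due to Lax and Phillips \cite{lax_phillips}, who used monotonicity to find at least $cr^2$ purely imaginary resonances for an obstacle. It was extended to other boundary conditions and to perfect conductors in \cite{beale}, and to potentials in \cite{vasy}, and it requires the perturbation to have one sign. The second method compares the resonances with the coefficients of the heat or wave trace. It yields infinitely many resonances for smooth real potentials \cite{melrose,sabarreto_zworski} and for smooth metrics in $\R^3$ \cite{sabarreto_tang}, and for potentials it gives bounds of up to linear growth \cite{christiansen1999,sabarreto}. Smith and Zworski \cite{smith_zworski} treated bounded potentials by showing that a full expansion of the heat trace forces smoothness, and the principle that a shortage of resonances implies regularity goes back to their work. The maximal order of growth is known to occur for generic potentials \cite{christiansen_hislop,cunningham}, but results of this type do not decide whether a given potential has this property.

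Much less is known for electromagnetic scattering by a penetrable medium, in which the electric field satisfies
\begin{equation}\label{maxwell}
\curl\curl\bE-k^2\epsilon\bE=\mathbf 0\quad\text{in }\R^3.
\end{equation}
For a homogeneous ball the resonances are roots of explicit determinants, and we refer to \cite{waters} for a recent analysis. For particles of high refractive index, subwavelength resonances were constructed in \cite{ammari_li_zou}. We are not aware of an earlier lower bound for a general permittivity $\epsilon$. The contrast $q:=\epsilon-1$ may change sign, as it does for a composite in a background of intermediate permittivity, and then monotonicity is lost. Moreover, $\epsilon$ belongs to the principal part of the Maxwell system, so that no trace expansion is available when it is rough.

We will avoid such expansions by proving an inequality. Our main result (Theorem \ref{theorem_main}) states that for every bounded, measurable, uniformly positive $\epsilon$ with compactly supported contrast the resonances $k_j$ satisfy
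\begin{equation}\label{main}
\int_{\R^3}\min\{|\eta|,\tau\}\,|\hat q(\eta)|^2\,d\eta\le C\sum_j\frac{\min\{|k_j|,\tau\}}{|k_j|^3}\qquad\text{for all }\tau>0,
\end{equation}
where $C$ depends only on the upper and lower bounds of $\epsilon$. As a simple example, suppose that $\epsilon$ is nonconstant and takes finitely many values, on arbitrary measurable sets. The left-hand side of \eqref{main} then grows at least like $\log\tau$, and it follows that $\limsup_{r\to\infty}N(r)/r^2>0$. Rougher media have more resonances. If $q$ lies in no Sobolev space of positive order, then $N(r)$ has order of growth exactly three, which gives an explicit criterion for maximal order. We also prove that there are infinitely many resonances if $q$ is smooth or has one sign. For nonsmooth contrasts in $H^{1/2}(\R^3)$ which change sign, \eqref{main} shows that resonances exist, but we do not prove that there are infinitely many.

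The paper is organized in the following way. In Section \ref{sec_problem} we identify the resonances with the zeros of an entire function of order at most three, which is built by comparing \eqref{maxwell} with the electrostatic problem for the same medium. Section \ref{sec_det} contains the central estimate, which bounds from below the difference between the logarithm of this function and its Weyl term. We derive \eqref{main} and its consequences in Section \ref{sec_bounds}, and we treat smooth and one-signed contrasts in Section \ref{sec_special}. Section \ref{sec_conclusion} lists some remaining questions, and an appendix records the required properties of the free Green's function.

\section{The scattering problem and its resonances}\label{sec_problem}

The following hypothesis is in force throughout the paper.

\begin{assumption}\label{assumption}
The function $\epsilon:\R^3\to\R$ is measurable, and $\epsilon_-\le\epsilon\le\epsilon_+$ for constants $0<\epsilon_-\le1\le\epsilon_+$. The contrast $q=\epsilon-1$ vanishes outside of the ball $B=\{|x|<a\}$ and is not zero almost everywhere.
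\end{assumption}

We write $\bL^2:=L^2(\R^3;\mathbb C^3)$, we regard $\bL^2(B)$ as a subspace of $\bL^2$, and we denote by $\chi$ the characteristic function of $B$. The Fourier transform is normalized to be unitary, and $g(D)$ is the Fourier multiplier with symbol $g(\xi)$. The multipliers $Q$ and $P$ with symbols $Q(\xi):=\xi\xi^T/|\xi|^2$ and $P(\xi):=I-Q(\xi)$ are the orthogonal projections onto gradients and divergence-free fields, respectively.

\begin{remark}\label{remark_ideals}
We denote the Schatten classes by $\cS_p$ and their norms by $\norm{\cdot}_p$, and we use the following facts from \cite[Chapters 4 and 9]{simon}. We have $\norm{\chi g(D)}_p\le C\norm{g}_{L^p}$ for $2\le p<\infty$, and hence $\norm{\chi g(D)\chi}_1\le C\norm{g}_{L^1}$. For $1\le p<2$ we have $\chi g(D)\in\cS_p$ if $|g(\xi)|\le C(1+|\xi|)^{-m}$ with $mp>3$. The regularized determinant $\det_2(I+K)$ is an analytic function of $K\in\cS_2$ which depends only on the nonzero eigenvalues of $K$. It vanishes precisely when $I+K$ is not invertible, and
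\[
\abs{\det\nolimits_2(I+K)}\le e^{\norm{K}_2^2/2},\qquad \bigl(\log\det\nolimits_2(I+K)\bigr)'=\Tr\bigl[((I+K)^{-1}-I)K'\bigr].
\]
\end{remark}

It is convenient to write $k=i\tau$. With $\Phi_\tau(x):=e^{-\tau|x|}/(4\pi|x|)$ we define
\[
T(\tau)\mathbf f:=\chi(\tau^2-\nabla\dv)(\Phi_\tau*\mathbf f),\qquad \mathbf f\in\bL^2(B),\quad\tau\in\mathbb C.
\]
The scattering problem for \eqref{maxwell} is the Lippmann--Schwinger equation $(I+T(\tau)q)\bE=\bE^i$ in $\bL^2(B)$. For $\Re\tau>0$ we have
\begin{equation}\label{T_symbol}
T(\tau)=\chi\bigl(Q+\tau^2(-\Delta+\tau^2)^{-1}P\bigr)\chi=\tau^2\chi(\curl\curl+\tau^2)^{-1}\chi .
\end{equation}
The next lemma is proven in the Appendix.

\begin{lemma}\label{lemma_kernel}
We have $T(\tau)=\chi Q\chi+W(\tau)$ and $W(\tau)=\tau^2\chi|D|^{-2}P\chi+U(\tau)$, where $\chi|D|^{-2}P\chi\in\cS_2$ and $U$ is an entire function with values in $\cS_1$. Moreover, $U(\tau)=O(\tau^3)$ as $\tau\to0$,
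\begin{equation}\label{U_facts}
\Tr(qU(\tau))=-\frac{\tau^3}{2\pi}\int q\,dx,\qquad\text{and}\qquad\norm{U(\tau)}_1\le C(1+|\tau|)^5\ \text{ for }\Re\tau\ge0.
\end{equation}
The operator $Y(\tau):=T(-\tau)-T(\tau)=U(-\tau)-U(\tau)$ has the kernel
\begin{equation}\label{Y}
\frac{\tau^3}{8\pi^2}\int_{\mathbb S^2}e^{\tau\omega\cdot(x-y)}(I-\omega\omega^T)\,ds(\omega).
\end{equation}
\end{lemma}

We first solve the electrostatic problem, which corresponds to $\tau=0$. The operator $Q\epsilon Q$ is invertible on $Q\bL^2$, and we set
\begin{equation}\label{Gamma}
\Gamma:=Q(Q\epsilon Q)^{-1}Q,\qquad M:=q-q\Gamma q,\qquad\text{so that}\quad \epsilon_+^{-1}Q\le\Gamma\le\epsilon_-^{-1}Q.
\end{equation}
From $Q\epsilon\Gamma=\Gamma\epsilon Q=Q$ we see that $I+T(0)q$ has the inverse $I-\chi\Gamma q$ on $\bL^2(B)$, and hence
\begin{equation}\label{factor}
I+T(\tau)q=(I+W(\tau)M)(I+T(0)q).
\end{equation}
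Thus $I+T(\tau)q$ is an entire family of Fredholm operators of index zero which is invertible at $\tau=0$.

We call $k=i\tau$ a \emph{resonance} if $I+T(\tau)q$ is not invertible. These are the nonzero poles of the continued resolvent $\chi(\curl\curl-k^2\epsilon)^{-1}\chi=\tau^{-2}(I+T(\tau)q)^{-1}T(\tau)$. We list the resonances as $\{k_j\}$ according to their algebraic multiplicities in the sense of \cite{gohberg_sigal}, and we set $N(r):=\#\{j:|k_j|\le r\}$. By \eqref{factor} the numbers $-ik_j$ are the zeros, with multiplicity, of the entire function
\begin{equation}\label{det}
\cD(\tau):=\det\nolimits_2(I+W(\tau)M)\,\exp\bigl(-\Tr(U(\tau)q\Gamma q)\bigr).
\end{equation}
Since $\norm{W(\tau)}_2=O(\tau^2)$, the first factor is $1+O(\tau^4)$ near the origin, and therefore
\begin{equation}\label{at_zero}
\cD(\tau)=1+O(\tau^3)\quad\text{as }\tau\to0.
\end{equation}

Suppose that $\Re\tau>0$ and $(I+T(\tau)q)\bE=\mathbf 0$. Then \eqref{T_symbol} extends $\bE$ to a solution of \eqref{maxwell} in $\mathbf H(\curl,\R^3)$, and the identity $\norm{\curl\bE}^2+\tau^2(\epsilon\bE,\bE)=0$ gives $\bE=\mathbf 0$. It follows that $\Im k_j\le0$ for all $j$. We do not need to exclude real resonances, and so we make no use of unique continuation.

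The exponential factor in \eqref{det} has been chosen so that $\cD$ has finite order, as we show next. The resulting upper bound is the analogue of those in \cite{sjostrand_zworski,zworski1989}.

\begin{theorem}\label{theorem_growth}
There is a constant $C$ such that $\log|\cD(\tau)|\le C(1+|\tau|)^3$ for all $\tau\in\mathbb C$. In particular, $N(r)=O(r^3)$.
\end{theorem}

\begin{proof}
We let $\Re\tau\ge0$ and $b(\tau):=(1+|\tau|)^3+\norm{W(\tau)}_2^2+\norm{U(\tau)}_1$. It is immediate that $\log|\cD(\tau)|\le Cb(\tau)$, and we claim that the same bound holds for $\cD(-\tau)$.

In \eqref{Y} we replace $e^{\tau\omega\cdot x}$ by its Taylor polynomial of degree $L:=\lceil C_1(1+|\tau|)\rceil$, and we call the resulting operator $Y_1$. The polynomials of degree at most $L$ restricted to $\mathbb S^2$ form a space of dimension $(L+1)^2$, so that $Y_1$ has rank at most $n:=3(L+1)^2$. The Taylor remainder is at most $e^{-L+ea|\tau|}$ on $B$. For $C_1$ sufficiently large the operator $Y_2:=Y(\tau)-Y_1$ therefore satisfies $\norm{Y_2}_1\le1$, while $\norm{Y_1}_1\le e^{C(1+|\tau|)}$. With $K:=(W(\tau)+Y_2)M$ we define
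\[
g(z):=\det\nolimits_2(I+K+zY_1M)\,e^{z\Tr(Y_1M)}.
\]
This is a polynomial of degree at most $n$. Indeed, it equals $\det_2(I+K)\det(I+z(I+K)^{-1}Y_1M)$ if $I+K$ is invertible, and the general case follows by continuity in $K$. On the circle $|z|=(1+\norm{Y_1}_1)^{-1}$ we have $\log|g|\le Cb(\tau)$, and the maximum principle for $z^{-n}g(z)$ outside of this circle yields
\[
\log|g(1)|\le Cb(\tau)+n\log(1+\norm{Y_1}_1)\le Cb(\tau).
\]
Since $-q\Gamma q=M-q$, we have
\[
\cD(-\tau)=g(1)\exp\bigl(\Tr(Y_2M)-\Tr(qY(\tau))-\Tr(U(\tau)q\Gamma q)\bigr).
\]
By \eqref{U_facts} the trace of $qY(\tau)$ is a constant multiple of $\tau^3$, and the claim follows.

Lemma \ref{lemma_kernel} gives $b(\tau)\le C(1+|\tau|)^{10}$, so that $\cD$ has order at most ten. If $|\arg\tau|\le\frac\pi2-\frac\pi{40}$, then $\bigl||\xi|^2+\tau^2\bigr|\ge c(|\xi|^2+|\tau|^2)$. Applying Remark \ref{remark_ideals} to
\begin{equation}\label{WU}
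W(\tau)=\chi\frac{\tau^2P}{|D|^2+\tau^2}\chi,\qquad U(\tau)=-\chi\frac{\tau^4P}{|D|^2(|D|^2+\tau^2)}\chi,
\end{equation}
we obtain $b(\tau)\le C(1+|\tau|)^3$ for such $\tau$. The desired bound thus holds outside of two sectors of opening $\pi/20$ about the imaginary axis. Within these sectors it follows from the Phragm\'en--Lindel\"of principle applied to $\cD(\tau)e^{\mp iC\tau^3}$. Jensen's formula gives the bound on $N(r)$.
\end{proof}

\section{The determinant at imaginary wave numbers}\label{sec_det}

We now study $\cD(\tau)$ for $\tau>0$. In this section the constants $c,C>0$ depend only on $\epsilon_\pm$. On the space $P\bL^2$ we introduce $A:=-\Delta+\tau^2$ and, for $0\le\theta\le1$,
\[
\epsilon_\theta:=P\epsilon P-\theta Pq\Gamma qP,\qquad K_\theta:=\tau^2A^{-1/2}(\epsilon_\theta-I)A^{-1/2}.
\]
Since $P\Gamma=0$, we have $\epsilon_1=P(\epsilon-\epsilon\Gamma\epsilon)P$, which means that
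\[
(\epsilon_1\mathbf u,\mathbf u)=\min_{\mathbf v\in Q\bL^2}(\epsilon(\mathbf u+\mathbf v),\mathbf u+\mathbf v)\ge\epsilon_-\norm{\mathbf u}^2,\qquad\mathbf u\in P\bL^2.
\]
It follows that $\epsilon_-\le\epsilon_\theta\le\epsilon_+$ and $I+K_\theta\ge\epsilon_-$. Each $K_\theta$ is self-adjoint and lies in $\cS_2$, because $\chi A^{-1/2}\in\cS_4$. As $\epsilon_1-I=PMP$, the operators $K_1$ and $W(\tau)M$ have the same nonzero eigenvalues. With $\phi(t):=t-\log(1+t)$ we conclude from \eqref{det} and \eqref{WU} that $\cD(\tau)>0$ and
\begin{equation}\label{split}
\log\cD(\tau)=h(\tau)-\Tr\phi(K_1),\qquad h(\tau):=\tau^4\norm{\Gamma^{1/2}qP|D|^{-1}A^{-1/2}}_2^2.
\end{equation}

The quantity $h$ measures the coupling of divergence-free fields to gradients by the medium, and it has no counterpart for the Helmholtz equation. We first compare it with
\[
\mathcal E(\tau):=\tau^2\int_{\R^3}\min\{|\eta|,\tau\}\,|\hat q(\eta)|^2\,d\eta .
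\]

\begin{lemma}\label{lemma_h}
For all $\tau>0$ we have $c\,\mathcal E(\tau)\le h(\tau)\le C\mathcal E(\tau)$.
\end{lemma}

\begin{proof}
By \eqref{Gamma} we may replace $\Gamma^{1/2}$ by $Q$. The squared Frobenius norm of $Q(\xi+\eta)P(\xi)$ is $\sin^2\vartheta$, where $\vartheta$ is the angle between $\xi$ and $\xi+\eta$. Computing the Hilbert--Schmidt norm in Fourier variables, we find that $h(\tau)$ is comparable to
\[
\int|\hat q(\eta)|^2\psi(\eta)\,d\eta,\qquad\psi(\eta):=\int\frac{\tau^4\sin^2\vartheta}{|\xi|^2(|\xi|^2+\tau^2)}\,d\xi .
\]
The inequality $\sin\vartheta\le\min\{1,|\eta|/|\xi|\}$ gives $\psi(\eta)\le C\tau^2\min\{|\eta|,\tau\}$. If $|\xi|\le|\eta|$, then
\[
\sin\vartheta=\frac{|\xi\times\eta|}{|\xi||\xi+\eta|}\ge\frac{|\xi\times\eta|}{2|\xi||\eta|},
\]
and integration over $|\xi|\le\min\{|\eta|,\tau\}$ gives $\psi(\eta)\ge c\tau^2\min\{|\eta|,\tau\}$.
\end{proof}

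The operator $\Gamma$ also enters the second term of \eqref{split}. The next lemma shows that it cannot cancel $h$, however large the contrast may be.

\begin{lemma}\label{lemma_coupling}
For all $\tau>0$ we have $\epsilon_-h(\tau)\le\log\cD(\tau)+\Tr\phi(K_0)\le\epsilon_+h(\tau)$.
\end{lemma}

\begin{proof}
We set $G:=\Gamma^{1/2}qPA^{-1/2}\in\cS_4$, so that $\frac{d}{d\theta}K_\theta=-\tau^2G^*G$. Since $\Tr\phi(K_\theta)=-\log\det_2(I+K_\theta)$, we have
\[
-\frac{d}{d\theta}\Tr\phi(K_\theta)=\tau^2\Tr\bigl[G\bigl(I-(I+K_\theta)^{-1}\bigr)G^*\bigr].
\]
The operator $K_\theta$ lies between $\tau^2(\epsilon_--1)A^{-1}$ and $\tau^2(\epsilon_+-1)A^{-1}$. As inversion reverses the order of positive operators, it follows that
\[
\tau^2(\epsilon_--1)(-\Delta+\tau^2\epsilon_-)^{-1}\le I-(I+K_\theta)^{-1}\le\tau^2(\epsilon_+-1)(-\Delta+\tau^2\epsilon_+)^{-1}.
\]
Moreover, $0\le\tau^4\Tr[G(-\Delta+\tau^2\epsilon_\pm)^{-1}G^*]\le h(\tau)$. Recalling that $\epsilon_-\le1\le\epsilon_+$, we obtain
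\[
(\epsilon_--1)h(\tau)\le-\frac{d}{d\theta}\Tr\phi(K_\theta)\le(\epsilon_+-1)h(\tau).
\]
The result follows from \eqref{split} upon integrating over $0\le\theta\le1$.
\end{proof}

It remains to compare $\Tr\phi(K_0)$ with its phase space approximation $w\tau^3$, where
\[
w:=\frac{2}{(2\pi)^3}\iint\phi\Bigl(\frac{q(x)}{1+|\xi|^2}\Bigr)\,dx\,d\xi .
\]
The inequality below is of the same type as the Golden--Thompson--Symanzik bound for the partition function (cf.\ \cite[Chapter 8]{simon}). We give a variational proof which accommodates the divergence constraint and also provides the asymptotics for measurable $q$.

\begin{lemma}\label{lemma_weyl}
We have $\Tr\phi(K_0)\le w\tau^3$ for all $\tau>0$, and $\tau^{-3}\Tr\phi(K_0)\to w$ as $\tau\to\infty$.
\end{lemma}

\begin{proof}
For $\nu\ge1$ we write $V:=\tau^2q$, $A_\nu:=-\Delta+\tau^2\nu$ and $R:=A_\nu^{-1}P$. We also write $R_V:=(A_\nu+PVP)^{-1}P$, where the inverse is taken on $P\bL^2$. The function $-\log\det_2(I+VR)$ equals $\Tr\phi(K_0)$ at $\nu=1$ and tends to zero as $\nu\to\infty$. Differentiating it and using $(I+VR)^{-1}=I-VR_V$, we see that
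\begin{equation}\label{j_int}
\Tr\phi(K_0)=\tau^2\int_1^\infty j(\nu)\,d\nu,\qquad j(\nu):=\Tr(RVR_VVR).
\end{equation}
The scalar version of this computation gives
\begin{equation}\label{j0_int}
w=\int_1^\infty j_0(\nu)\,d\nu,\qquad j_0(\nu):=\frac{2}{(2\pi)^3}\iint\frac{q(x)^2\,dx\,d\xi}{(|\xi|^2+\nu)^2(|\xi|^2+\nu+q(x))}.
\end{equation}
For operators $X$ with $X=PX$ and $A_\nu^{1/2}X\in\cS_2$ we define
\[
J(X):=2\Re\Tr(X^*VR)-\norm{A_\nu^{1/2}X}_2^2-\Tr(X^*VX).
\]
Completing the square shows that the maximum of $J$ is $j(\nu)$ and that it is attained at $X_0:=R_VVR=R-R_V$. We observe that $X_0$ is self-adjoint.

Every $X\in\cS_2$ has a matrix symbol $\sigma\in L^2(\R^6)$ such that
\[
X\mathbf u=\Op(\sigma)\mathbf u:=(2\pi)^{-3/2}\int e^{ix\cdot\xi}\sigma(x,\xi)\hat{\mathbf u}(\xi)\,d\xi,\qquad\norm{X}_2^2=(2\pi)^{-3}\iint|\sigma|^2\,dx\,d\xi .
\]
Multiplication of $X$ on the left by a function of $x$, or on the right by a function of $D$, acts pointwise on $\sigma$. Self-adjointness gives $\|A_\nu^{1/2}X_0\|_2=\|X_0A_\nu^{1/2}\|_2$. Hence, if $\sigma$ is the symbol of $X_0$, then
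\[
j(\nu)=(2\pi)^{-3}\iint\Bigl(\frac{2V(x)\Re\operatorname{tr}(\sigma^*P(\xi))}{|\xi|^2+\tau^2\nu}-\bigl(|\xi|^2+\tau^2\nu+V(x)\bigr)|\sigma|^2\Bigr)dx\,d\xi .
\]
We maximize the integrand pointwise in $\sigma$, use $|P(\xi)|^2=2$, and rescale $\xi$ to obtain $j(\nu)\le\tau j_0(\nu)$. By \eqref{j_int} and \eqref{j0_int} this proves the first assertion.

For the second assertion we fix $\nu$ and a real function $\beta\in C_0^\infty(\R^6)$. We set $b(x,\xi):=\beta(x,\xi)P(\xi)$, and we use a subscript $\tau$ to indicate that $\xi$ is replaced by $\xi/\tau$. If $f(\xi)$ is either $P(\xi)$ or $(|\xi|^2+\nu)^{1/2}P(\xi)$, and if $\hat b$ is the Fourier transform of $b$ in $x$, then
\[
\tau^{-3}\norm{f(D/\tau)\Op(b_\tau)-\Op((fb)_\tau)}_2^2=(2\pi)^{-3}\iint\abs{\bigl(f(\xi+\eta/\tau)-f(\xi)\bigr)\hat b(\eta,\xi)}^2d\eta\,d\xi ,
\]
which tends to zero as $\tau\to\infty$ by dominated convergence. For $X:=\tau^{-2}P\Op(b_\tau)$ it follows that
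\[
\lim_{\tau\to\infty}\tau^{-1}J(X)=\frac{2}{(2\pi)^3}\iint\Bigl(\frac{2q\beta}{|\xi|^2+\nu}-(|\xi|^2+\nu+q)\beta^2\Bigr)dx\,d\xi .
\]
The supremum of the right-hand side over $\beta$ is $j_0(\nu)$, and so $\tau^{-1}j(\nu)\to j_0(\nu)$. Dominated convergence in \eqref{j_int} completes the proof.
\end{proof}

Since $\hat q\in L^2$, dominated convergence also shows that $\mathcal E(\tau)=o(\tau^3)$ as $\tau\to\infty$. Combining the three lemmas, we arrive at the following estimate.

\begin{theorem}\label{theorem_estimate}
The function $F(\tau):=\log\cD(\tau)+w\tau^3$ satisfies $F(\tau)\ge c\,\mathcal E(\tau)$ for all $\tau>0$, and $F(\tau)=o(\tau^3)$ as $\tau\to\infty$.
\end{theorem}

\section{Lower bounds on the number of resonances}\label{sec_bounds}

The zeros of $\cD$ determine it up to the exponential of a cubic polynomial. Three coefficients of this polynomial are fixed by \eqref{at_zero}, and the last one is fixed by Theorem \ref{theorem_estimate}. This allows us to prove our main result.

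\begin{theorem}\label{theorem_main}
Under Assumption \ref{assumption} the inequality \eqref{main} holds with a constant $C$ that depends only on $\epsilon_-$ and $\epsilon_+$. With the same constant we have
\begin{equation}\label{sobolev}
\int_{\R^3}|\eta|^{2s}|\hat q(\eta)|^2\,d\eta\le C\sum_j|k_j|^{2s-3},\qquad 0\le s\le\tfrac12 .
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $\sum_j|k_j|^{-3}<\infty$, since otherwise the right-hand sides are infinite. We set $z_j:=ik_j$, so that $\Re z_j\ge0$ and the zeros of $\cD$ are the points $-z_j$. By Theorem \ref{theorem_growth} and the Hadamard factorization theorem,
\[
\cD(\tau)e^{w\tau^3}=e^{p(\tau)}\prod_jE(\tau/z_j),\qquad E(u):=(1+u)e^{-u+u^2/2},
\]
where $p$ is a polynomial of degree at most three with $p(0)=0$, and an empty product equals one. The product is $1+O(\tau^3)$ near the origin, and so \eqref{at_zero} implies that $p(\tau)=p_3\tau^3$.

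If $\Re u\ge0$, then $0\le\log|1+u|\le|u|$. Together with the Taylor expansion at zero this gives
\begin{equation}\label{E_bound}
\bigl|\log|E(u)|\bigr|\le C_0\min\{|u|^2,|u|^3\},\qquad\Re u\ge0,
\end{equation}
for an absolute constant $C_0$. By dominated convergence, $\sum_j\log|E(\tau/z_j)|=o(\tau^3)$ as $\tau\to+\infty$. Since $F(\tau)=o(\tau^3)$ as well, we must have $\Re p_3=0$, and we obtain the identity
\begin{equation}\label{trace}
F(\tau)=\sum_j\log|E(\tau/z_j)|,\qquad\tau>0.
\end{equation}
Theorem \ref{theorem_estimate} and \eqref{E_bound} now give $c\,\mathcal E(\tau)\le C_0\tau^2\sum_j|k_j|^{-3}\min\{|k_j|,\tau\}$, which is \eqref{main}.

For $0<s<1/2$ we integrate \eqref{main} against $\tau^{2s-2}\,d\tau$, using
\[
\int_0^\infty\min\{\rho,\tau\}\,\tau^{2s-2}\,d\tau=\frac{\rho^{2s}}{2s(1-2s)},
\]
and we obtain \eqref{sobolev}. The case $s=1/2$ follows by letting $\tau\to\infty$ in \eqref{main}, and the case $s=0$ follows by dividing by $\tau$ and letting $\tau\to0$.
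\end{proof}

The \emph{order of growth} of the resonances is $\limsup_{r\to\infty}\log N(r)/\log r$. If this number is less than $\gamma$, then $\sum_j|k_j|^{-\gamma}$ converges. The next result is therefore immediate from \eqref{sobolev} and Theorem \ref{theorem_growth}.

\begin{corollary}\label{cor_order}
Every medium satisfying Assumption \ref{assumption} has a resonance. If $q\notin H^s(\R^3)$ for some $0<s\le1/2$, then there are infinitely many resonances and their order of growth is at least $3-2s$. If $q\notin H^s(\R^3)$ for every $s>0$, then the order of growth is exactly three.
\end{corollary}

For media with interfaces, \eqref{main} gives a more precise statement.

\begin{corollary}\label{cor_jump}
Suppose that one of the following conditions holds:
\begin{itemize}
\item[(i)] the essential range of $\epsilon$ is not an interval, which is the case if $\epsilon$ takes finitely many values;
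\item[(ii)] near some point $x_0$ the function $\epsilon$ is continuous up to each side of a $C^1$ surface through $x_0$, and its two limits at $x_0$ differ.
\end{itemize}
Then $\limsup_{r\to\infty}N(r)/r^2>0$.
\end{corollary}

\begin{proof}
We first show that there are a constant $c_1>0$ and a nonempty open cone such that
\begin{equation}\label{jump}
\norm{q(\cdot+y)-q}_{L^2}^2\ge c_1|y|
\end{equation}
for all sufficiently small $y$ in the cone. In case (ii) we take a narrow cone about the normal at $x_0$. The points $x$ near $x_0$ for which $x$ and $x+y$ lie on opposite sides of the surface then fill a set of measure comparable to $|y|$, and \eqref{jump} follows.

In case (i) the essential range has a gap $(\alpha,\beta)$. One of the sets $\{\epsilon\le\alpha\}$ and $\{\epsilon\ge\beta\}$ is contained in $B$, and we call it $\Omega$. It has positive measure, and $|q(x+y)-q(x)|\ge(\beta-\alpha)|1_\Omega(x+y)-1_\Omega(x)|$. With $n:=\lceil2a/|y|\rceil$ the triangle inequality gives
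\[
n\norm{1_\Omega(\cdot+y)-1_\Omega}_{L^1}\ge\norm{1_\Omega(\cdot+ny)-1_\Omega}_{L^1}=2|\Omega|,
\]
which again implies \eqref{jump}.

Since $\int_{|y|>1/\tau}|e^{i\eta\cdot y}-1|^2|y|^{-4}\,dy\le C\min\{|\eta|,\tau\}$, Plancherel's theorem and \eqref{jump} show that the left-hand side of \eqref{main} is at least $c_2\log\tau$ for large $\tau$, with $c_2>0$. If $N(r)=o(r^2)$, then summation by parts shows that
\[
\sum_{|k_j|\le\tau}|k_j|^{-2}+\tau\sum_{|k_j|>\tau}|k_j|^{-3}=o(\log\tau),
\]
in contradiction to \eqref{main}.
\end{proof}

\section{Smooth contrasts and contrasts of one sign}\label{sec_special}

If $q\in H^{1/2}(\R^3)$, then the left-hand side of \eqref{main} is bounded, and additional information is needed to produce infinitely many resonances. For smooth media we combine \eqref{trace} with the absence of a logarithmic term in the expansion of $F$. This use of the odd dimension is familiar from \cite{melrose,sabarreto_zworski}.

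\begin{theorem}\label{theorem_smooth}
If $\epsilon\in C^\infty(\R^3)$, then $\sum_j|k_j|^{-1}=\infty$.
\end{theorem}

\begin{proof}
We write $\lambda:=\tau^2>0$ and $R:=(-\Delta+\lambda)^{-1}$, and we denote derivatives in $\lambda$ by primes. We set $X:=\curl R\chi$ and $Z:=M(I+WM)^{-1}=q(I+Tq)^{-1}$. Then $W'=X^*X$, $Z'=-ZW'Z\in\cS_2$, and $U''=W''\in\cS_1$. By \eqref{det} the function
\[
f:=\log\cD+\Tr(qU)=\log\det\nolimits_2(I+WM)+\Tr(UM)
\]
satisfies $f'=\Tr[W'(Z-M)]+\Tr(U'M)$, and hence
\begin{equation}\label{f2}
f''=\Tr(W''Z)+\Tr(W'Z').
\end{equation}

We next relate \eqref{f2} to the nonnegative self-adjoint elliptic operator $\mathcal L:=\curl\epsilon^{-1}\curl-\nabla\dv$. Given $\mathbf g\in\bL^2$, we set
\[
\mathbf J:=ZX^*\mathbf g,\qquad\bE:=\curl R\mathbf g-(Q+\lambda RP)\mathbf J,\qquad\mathbf H:=R\mathbf g+\curl R\mathbf J .
\]
The definition of $Z$ gives $\mathbf J=q\bE$, and so $\curl\mathbf H=\bE+\mathbf J=\epsilon\bE$. Since $\curl\bE=\curl\curl R\mathbf g-\lambda\curl R\mathbf J$, it follows that $(\mathcal L+\lambda)\mathbf H=\mathbf g$. In other words,
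\[
(\mathcal L+\lambda)^{-1}-R=XZX^*.
\]
By Remark \ref{remark_ideals} we have $X\in\cS_4$ and $X'\in\cS_{4/3}$. We may therefore differentiate this identity and take the trace, and comparison with \eqref{f2} yields
\[
f''=-\Tr\bigl[(\mathcal L+\lambda)^{-2}-R^2\bigr]=\Tr\bigl[(\mathcal L+\lambda)^{-2}\mathcal VR+(\mathcal L+\lambda)^{-1}\mathcal VR^2\bigr],
\]
where $\mathcal V:=\mathcal L+\Delta$ is a second order operator with coefficients in $C_0^\infty(\R^3)$.

We now apply the semiclassical calculus with $\hbar:=1/\tau$ (cf.\ \cite[Chapters 7--9]{dimassi_sjostrand}). The last operator in brackets is $\hbar^4$ times an $\hbar$-pseudodifferential operator whose symbol has an expansion $\sum_n\hbar^nr_n(x,\xi)$ in the class of symbols which are $O((1+|\xi|)^{-4})$ and rapidly decreasing in $x$. The symbols of $\hbar^2\mathcal L$ and $\hbar^2\Delta$ are invariant under $(\hbar,\xi)\mapsto(-\hbar,-\xi)$. The asymptotic formulas for compositions and inverses preserve this invariance, and so $r_n$ is odd in $\xi$ for odd $n$. The trace is $(2\pi\hbar)^{-3}$ times the integral of the trace of the symbol, and we conclude that
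\[
f''=\gamma_0\lambda^{-1/2}+\gamma_1\lambda^{-3/2}+O(\lambda^{-5/2})\quad\text{as }\lambda\to\infty
\]
for some constants $\gamma_0,\gamma_1$. We integrate twice and recall from \eqref{U_facts} that $F-f$ is a multiple of $\tau^3$. It follows that $F(\tau)$ differs from a polynomial in $\tau$ by $O(1/\tau)$.

If $\sum_j|k_j|^{-1}<\infty$, then \eqref{trace} shows that the function $\sum_j\log|1+\tau/z_j|$ has the same property. This function is $o(\tau)$ by dominated convergence, and hence it must be bounded as $\tau\to\infty$. However, each of its terms is nonnegative and tends to infinity, and there is at least one term by Corollary \ref{cor_order}. This contradiction proves the theorem.
\end{proof}

We finally consider contrasts of one sign, which include all media with $\epsilon\ge1$. Here we follow the index argument of Lax and Phillips \cite{lax_phillips}. As $|q|$ need not be bounded below on any ball, we supplement it with the Remez inequality of Brudnyi and Ganzburg \cite{brudnyi_ganzburg}. It states that if $\mathcal K\subset\R^3$ is a convex body, $\Omega\subset\mathcal K$ is measurable, and $|\Omega|\ge(1-\vartheta)|\mathcal K|$ with $0<\vartheta<1$, then every real polynomial $\varpi$ of degree at most $L$ satisfies
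\begin{equation}\label{remez}
\sup_{\mathcal K}|\varpi|\le \mathcal T_L\Bigl(\frac{1+\vartheta^{1/3}}{1-\vartheta^{1/3}}\Bigr)\sup_\Omega|\varpi|,
\end{equation}
where $\mathcal T_L$ is the Chebyshev polynomial. By composing with real linear functionals, the same inequality holds for polynomials with values in $\mathbb C^3$.

\begin{theorem}\label{theorem_sign}
If $q\ge0$ or $q\le0$ almost everywhere, then there is a constant $c>0$ such that for all large $t$ at least $ct^2$ resonances lie on the segment between $0$ and $-it$.
\end{theorem}

\begin{proof}
We write $q=\kappa p^2$ with $\kappa=\pm1$ and $p\ge0$, and for $t\ge0$ we consider the self-adjoint operator $S(t):=I+\kappa pT(-t)p$ on $\bL^2(B)$. We have $S(0)\ge\epsilon_-$, and $S(t)-S(0)$ is compact and depends continuously on $t$. The kernel of $S(t)$ has the same dimension as that of $I+T(-t)q$, which is at most the multiplicity of $-it$ as a resonance. By continuity of the eigenvalues, it suffices to find a subspace of dimension at least $ct^2$ on which $S(t)$ is negative definite. Since $0\le T(t)\le I$, we have
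\[
S(t)\le\epsilon_+I+\kappa pY(t)p .
\]

We choose $\delta>0$ such that $\Omega_0:=\{p>\delta\}$ has positive measure. After a translation (and an enlargement of $B$) we may assume that the origin is a point of density of $\Omega_0$. We fix $\vartheta$ so small that the constant in \eqref{remez} is at most $e^{L/16}$ for all $L$. We then fix $\rho>0$ so small that the symmetric set $\Omega_1:=\Omega_0\cap(-\Omega_0)\cap B_\rho$ satisfies $|\Omega_1|\ge(1-\vartheta/2)|B_\rho|$, where $B_\rho:=\{|x|\le\rho\}$. For $\mathbf g\in\bL^2(\Omega_1)$ we define
\[
(\mathcal G\mathbf g)(\omega):=(I-\omega\omega^T)\int_{\Omega_1}e^{t\omega\cdot x}\mathbf g(x)\,dx,\qquad\omega\in\mathbb S^2.
\]
If $\mathbf g(-x)=-\kappa\mathbf g(x)$, then $\mathcal G\mathbf g$ has the same parity. For $\mathbf f:=\mathbf g/p$, extended by zero, \eqref{Y} then gives
\[
(S(t)\mathbf f,\mathbf f)\le\epsilon_+\delta^{-2}\norm{\mathbf g}^2-\frac{t^3}{8\pi^2}\norm{\mathcal G\mathbf g}^2_{\bL^2(\mathbb S^2)} .
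\]
It is therefore enough to find, for large $t$, a space of such fields $\mathbf g$ of dimension at least $ct^2$ on which $\norm{\mathcal G\mathbf g}\ge\norm{\mathbf g}$.

We set $s:=\rho t$, and we let $\mathcal X$ be the span of the tangential fields $\omega\times\nabla_{\mathbb S^2}Y_n^m$ with $1\le n\le s/5$ and $(-1)^n=-\kappa$, where $Y_n^m$ are the spherical harmonics. Its dimension is at least $ct^2$. For $\boldsymbol\varphi\in\mathcal X$ with unit norm we define
\[
\mathbf v(x):=\int_{\mathbb S^2}e^{t\omega\cdot x}\boldsymbol\varphi(\omega)\,ds(\omega),\qquad\mathbf g:=\mathbf v|_{\Omega_1}=\mathcal G^*\boldsymbol\varphi ,
\]
and we note that $\mathbf g$ has the required parity. The Cartesian components of $\omega\times\nabla_{\mathbb S^2}Y_n^m$ are spherical harmonics of degree $n$. By the Funk--Hecke formula, the map from $\boldsymbol\varphi$ to $\mathbf v(\rho\,\cdot)|_{\mathbb S^2}$ multiplies the part of degree $n$ by $4\pi i_n(s)$, where
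\[
i_n(s)=\frac{s^n}{2^{n+1}n!}\int_{-1}^1e^{su}(1-u^2)^n\,du\ge\frac18\Bigl(\frac{7s}{32n}\Bigr)^ne^{s/2}\ge\frac18e^{s/2}.
\]
Here we have restricted the integral to $[1/2,3/4]$. It follows that $\sup_{B_\rho}|\mathbf v|\ge\frac25e^{s/2}$.

The Taylor polynomial of $\mathbf v$ of degree $L:=\lceil4s\rceil$ differs from $\mathbf v$ on $B_\rho$ by at most $\sqrt{4\pi}\,e^{-L+es}$, which is less than one for large $t$. By Chebyshev's inequality we have $|\mathbf v|\le C\norm{\mathbf g}$ on a subset of $\Omega_1$ of measure at least $(1-\vartheta)|B_\rho|$, with $C$ independent of $t$ and $\boldsymbol\varphi$. Thus \eqref{remez} yields
\[
\tfrac25e^{s/2}-1\le e^{(4s+1)/16}\bigl(C\norm{\mathbf g}+1\bigr),
\]
and hence $\norm{\mathbf g}\ge1$ for large $t$, uniformly in $\boldsymbol\varphi$. It follows that $\mathcal G^*$ is injective on $\mathcal X$ and that $\norm{\mathcal G\mathbf g}\ge(\mathcal G\mathbf g,\boldsymbol\varphi)=\norm{\mathbf g}^2\ge\norm{\mathbf g}$. The space $\mathcal G^*\mathcal X$ therefore has the required properties.
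\end{proof}

\section{Conclusion}\label{sec_conclusion}

We have shown that the resonances of an isotropic, nonmagnetic, lossless medium dominate the Fourier transform of its contrast in the sense of \eqref{main}. With no assumption on symmetry or on the sign of the contrast, this gives at least quadratic growth of the counting function along a sequence of radii for media with a jump, and the maximal order of growth for media with no positive Sobolev regularity. Together with the results of Section \ref{sec_special}, it shows that a medium with only finitely many resonances would need a contrast which lies in $H^{1/2}(\R^3)$, changes sign, and is not smooth.

We do not know whether such a medium exists. An extension of \eqref{sobolev} beyond $s=1/2$ would narrow this class, but it would require control of $F$ after the subtraction of a quadratic term, and our inequalities do not provide such control. It also remains open whether a homogeneous body with a smooth boundary of arbitrary shape always has order of growth three. Finally, for anisotropic media the quantity $h$ in \eqref{split} contributes to the Weyl term itself, so that a different argument would be needed.

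\section*{Appendix}

Here we prove Lemma \ref{lemma_kernel}. Since $T(0)=\chi Q\chi$, the operator $W(\tau)$ is given by convolution with $\tau^2\Phi_\tau I-\nabla\nabla^T(\Phi_\tau-\Phi_0)$. We write $r:=|x|$, $\hat x:=x/r$ and $z:=\tau r$. Direct differentiation shows that this kernel equals
\[
\frac{\tau^2}{8\pi r}(I+\hat x\hat x^T)+u_\tau(x),\qquad u_\tau(x):=\tau^3\bigl(\alpha(z)I+\beta(z)\hat x\hat x^T\bigr),
\]
where
\[
\alpha(z):=\frac{e^{-z}(z^2+z+1)-1}{4\pi z^3}-\frac1{8\pi z},\qquad\beta(z):=\frac{3-e^{-z}(z^2+3z+3)}{4\pi z^3}-\frac1{8\pi z}.
\]
The first term is the kernel of $\tau^2|D|^{-2}P$, and it is locally square integrable. The functions $\alpha$ and $\beta$ are entire with $\alpha(0)=-1/(6\pi)$ and $\beta(0)=0$, and they are bounded in $\Re z\ge0$ together with their first two derivatives. Hence for $\Re\tau\ge0$ we have
\[
|u_\tau|\le C|\tau|^3,\qquad|\nabla u_\tau|\le C|\tau|^4,\qquad|\nabla^2u_\tau|\le C\bigl(|\tau|^5+|\tau|^4r^{-1}\bigr),
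\]
and the same bounds hold when $(\tau,x)$ ranges over any bounded subset of $\mathbb C\times\R^3$.

We choose $\zeta\in C_0^\infty(\R^3)$ with $\zeta=1$ for $|x|\le2a$. The operator $U(\tau)$ is the restriction to $B$ of convolution with $\zeta u_\tau$, and $\tau\mapsto\zeta u_\tau$ is entire with values in $H^2(\R^3)$. The Fourier transform maps $H^2(\R^3)$ boundedly into $L^1(\R^3)$. By Remark \ref{remark_ideals} it follows that $U$ is entire with values in $\cS_1$ and satisfies the stated bounds, and that
\[
\Tr(qU(\tau))=\operatorname{tr}u_\tau(0)\int q\,dx=-\frac{\tau^3}{2\pi}\int q\,dx .
\]
Finally, we obtain \eqref{Y} by applying $\tau^2-\nabla\nabla^T$ to the identity
\[
\Phi_{-\tau}(x)-\Phi_\tau(x)=\frac{\sinh(\tau r)}{2\pi r}=\frac{\tau}{8\pi^2}\int_{\mathbb S^2}e^{\tau\omega\cdot x}\,ds(\omega).
\]

\end{document}
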